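\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Deg}{\mathsf{Deg}}
\newcommand{\Width}{\mathsf{Width}}
\newcommand{\CSp}{\mathsf{CSpace}}
\newcommand{\MSp}{\mathsf{MSpace}}
\newcommand{\VSp}{\mathsf{VSpace}}
\newcommand{\EF}{\mathit{EF}}
\newcommand{\Peb}{\mathit{Peb}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\NF}{\mathrm{NF}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\peb}[1]{\langle #1\rangle}

\begin{document}

\title{Pebbles, Monomials and Degree in Polynomial Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that degree is not a lower bound on space in polynomial calculus,
even up to a constant factor. For every $s\ge2$ we construct an 8-CNF formula
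of size $2^{O(s\log s)}$ which, over every field, can be refuted with
$3s+O(1)$ monomials in memory, although every refutation has degree greater
than $s^2/3$. The gap is optimal: it matches the theorem of Galesi,
Ko{\l}odziejczyk and Thapen that monomial space is at least of the order of
the square root of resolution width. The same formulas separate monomial
space from resolution clause space quadratically. They describe the
evaluation of a graph over a large alphabet, in the manner of the tree
evaluation problem. We prove that degree has to pay for a black pebbling of
the graph, whereas a refutation with few monomials can also use white
pebbles. In the other direction, we show that XOR substitution turns variable
space into monomial space. This gives formulas of size $O(n)$ with
linear-length, constant-width resolution refutations that require monomial
space $\Omega(n/\log n)$ over every field.
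\end{abstract}

\tableofcontents

\section{Introduction}

Four standard measures of the difficulty of refuting a CNF formula $F$ with
clauses of bounded length are related as follows, up to constant factors.
\begin{equation}\label{e:chain}
\Deg\;\lesssim\;\Width\;\lesssim\;\CSp,
\qquad\qquad
\sqrt{\Width}\;\lesssim\;\MSp\;\lesssim\;\CSp .
\end{equation}
Here $\Width$ is the length of the longest clause that a resolution
refutation must use, and $\CSp$ is the number of clauses that it must keep in
memory at once. Their counterparts in polynomial calculus are the degree
$\Deg$ and the number of monomials in memory $\MSp$.

For resolution the picture is simple: Atserias and Dalmau \cite{AD08} proved
that width is a lower bound on space. For polynomial calculus the best
general bound is the square root in (\ref{e:chain}), due to Galesi,
Ko{\l}odziejczyk and Thapen \cite{GKT19}. Three questions remain.

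\begin{description}
\item[Question 1.] Is $\MSp(F)=\Omega(\Deg(F))$? This would be the algebraic
version of the Atserias--Dalmau theorem (see \cite{FLMNV13,No13}).
\item[Question 2.] Is $\MSp(F)=\Omega(\Width(F))$? That is, can the square
root in \cite{GKT19} be removed?
\item[Question 3.] Is $\MSp(F)=\Omega(\CSp(F))$? Alekhnovich, Ben-Sasson,
Razborov and Wigderson \cite{ABRW02}, who introduced monomial space, showed
that it can save a constant factor over clause space. We know of no larger
saving before this paper.
\end{description}

We answer all three in the negative, with one family of formulas. For
Questions 1 and 2 the gap is the largest that (\ref{e:chain}) allows.

Our starting point is an idea of Cook, McKenzie, Wehr, Braverman and
Santhanam \cite{CMWBS12}. They let every node of a tree take a value in a
large alphabet $[k]$, determined from the values of its children by a table.
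Memory is then naturally counted in node values, that is, in pebbles. A
deterministic \emph{thrifty} program, which consults a table only at the
correct arguments, has to pay for a black pebbling. A nondeterministic
program can guess a value and check it later, and so it can use white pebbles
as well.

We reproduce this division inside polynomial calculus. Our formula says that
the sources of a graph have values, that values propagate through a table,
and that a target node has no value. Each entry of the table offers up to six
possible results. The statement that node $v$ has \emph{some} value is a
single monomial $m_v$, of degree $k$. The statement that $v$ has a value
\emph{provided that} $u$ has one is the binomial $(1-m_u)m_v$. A refutation
that is charged only for monomials can therefore assume a node now and
justify it later, which is what a white pebble does.

A refutation of low degree cannot mention $m_v$. It can speak only about a
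few individual values, and the choices in the table let an adversary steer
around them. We prove that such a refutation is in effect thrifty: it obtains
a value for a node only from values for the predecessors, and so it pays for
a black pebbling. White pebbles can save a quadratic amount, and this gives
the separation.

\subsection{Summary of Contributions}

\begin{itemize}
\item For all $p\ge2$ and $h\ge1$ we construct an 8-CNF formula of size
$p^{O(h)}$ such that, over every field (Theorem \ref{t:main}),
\begin{align*}
&\MSp\le p+2h+O(1),\\
&\Deg,\ \Width,\ \CSp\ \ge\ ph/3-O(1).
\end{align*}
Taking $p=h$ gives the quadratic gap. The refutation with few monomials has
polynomial length and does not need twin variables.

\item The lower bound comes from a general reduction. For every graph of
indegree two, the degree of a suitable evaluation formula is at least a third
of the black pebbling number (Theorem \ref{t:degree}).

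\item We prove that $\MSp(F[\oplus])\ge\VSp(F)/3-O(1)$, where $F[\oplus]$ is
the XOR substitution of $F$ and $\VSp$ is resolution variable space (Theorem
\ref{t:xor}). Hence black-white pebbling is a lower bound on the monomial
space of XOR pebbling formulas, whatever the length of the refutation
(Corollary \ref{c:xor}).
\end{itemize}

The quadratic gap occurs when the space is polylogarithmic in the size of the
formula. We do not obtain it for polynomially large space; see Section
\ref{s:conclusion}.

\subsection{Relation to previous work}

Polynomial calculus was introduced in \cite{CEI96}, clause space in
\cite{ET01,ABRW02}, and monomial space in \cite{ABRW02}. Monomial space lower
bounds for formulas with short clauses appear in \cite{FLNRT15,BG15}. Filmus
et al.\ \cite{FLMNV13} proved $\MSp(F[\oplus])=\Omega(\Width(F))$, which was
evidence for a positive answer to Questions 1 and 2. They also showed that
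space can be much \emph{larger} than degree.

Our formulas are a version of the OR-substituted pebbling formulas
\cite{BIW04}, with long disjunctions but short clauses. The extension of tree
evaluation to general graphs is due to Wehr \cite{We11}. Other links between
pebbling and algebraic proofs are known for the plain pebbling formulas.
Nullstellensatz degree corresponds to reversible pebbling \cite{dRMNR21}.
Jaser and Tor\'an \cite{JT24} relate degree in the weaker monomial calculus
to black pebbling, and variable space in polynomial calculus to black-white
pebbling. In full polynomial calculus those formulas have constant degree.

Wilber \cite{Wi88} showed that white pebbles save more than a constant
factor, and Kalyanasundaram and Schnitger \cite{KS91} made the saving
quadratic. Nordstr\"om \cite{No12} showed that such savings are possible with
each black pebble depending on only a bounded number of white ones, and used
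this to obtain resolution refutations in small space. Our pebble game is a
special case of his. Our graphs are a simple recursive family in the spirit
of these papers, and we analyze them from scratch.

The degree bound uses the reduction operators of Razborov \cite{Ra98} and
Alekhnovich and Razborov \cite{AR03}. Substitutions that respect the monomial
order are also used in this way by Conneryd et al.\ \cite{CdRNPR23}.

Theorem \ref{t:xor} is the analogue for monomials of the substitution theorem
of Ben-Sasson and Nordstr\"om \cite{BN11} for clauses. Beck, Nordstr\"om and
Tang \cite{BNT13} proved a version that loses a factor logarithmic in the
size of the refutation. That version gives trade-offs, but no bound on space
alone. Our proof combines the projections of \cite{BN11} with the disjoint
2-clauses of \cite{ABRW02}.

\subsection{Organization}

Section \ref{s:prelim} defines the formulas, the proof systems and the pebble
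games. Section \ref{s:connect} turns pebblings into refutations with few
monomials. Section \ref{s:pebbling} constructs the graphs and bounds their
pebbling numbers. Section \ref{s:bounds} assembles the separation, with the
degree lower bound in Subsection \ref{s:degree}. The monomial space lower
bound is in Subsection \ref{s:xor}.

\section{Preliminaries}\label{s:prelim}

Let $[k]=\{1,\ldots,k\}$. A \emph{graph} is a directed acyclic graph with a
distinguished \emph{target} node $z$, in which every node is either a source
or has an ordered pair of distinct predecessors. We fix a topological order
of the nodes.

\begin{defn}[Evaluation formulas]\label{d:formula}
A \emph{table} $T$ over $[k]$ assigns to every $(i,j)\in[k]^2$ a nonempty set
$T(i,j)\subseteq[k]$ of at most six elements. For a graph $G$, the formula
$\EF(G,T)$ has a variable $x_{v,l}$ for every node $v$ and $l\in[k]$, read as
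``$v$ has the value $l$''. Its clauses are:
\begin{enumerate}
\item the \emph{source rule} $x_{v,1}$, for every source $v$;
\item the \emph{step rule}
$\neg x_{u,i}\vee\neg x_{u',j}\vee\bigvee_{l\in T(i,j)}x_{v,l}$, for every
node $v$ with predecessors $(u,u')$ and all $i,j\in[k]$;
\item the \emph{target clause} $\neg x_{z,l}$, for every $l\in[k]$.
\end{enumerate}
The unnegated variables of a rule form its \emph{head}, and the negated ones
form its \emph{body}.
\end{defn}

This is an unsatisfiable 8-CNF formula. No clause prevents a node from having
several values. For $k=1$ we get the usual pebbling formula $\Peb(G)$.

\subsection{Proof systems}

Fix a field. We represent \emph{true} by $0$ and \emph{false} by $1$. The
polynomial of a clause is the product of a factor $x$ for each literal $x$
and a factor $1-x$ for each literal $\neg x$. It vanishes exactly when the
clause is satisfied.

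\begin{defn}[Polynomial calculus]
A \emph{PC refutation} of $F$ is a sequence of sets of polynomials, called
\emph{configurations}. The first is empty and the last contains $1$. Each
step erases a polynomial or adds one of the following: the polynomial of a
clause of $F$; a polynomial $x^2-x$; a linear combination of two polynomials
that are present; or the product of a variable and a polynomial that is
present.

A \emph{PCR refutation} also has a twin $\bar x$ for each variable $x$, and
may add $x+\bar x-1$. It represents a clause by one monomial, with $\bar x$
in place of $1-x$.

The \emph{degree} of a refutation is the largest degree of its polynomials.
Its \emph{monomial space} is the largest number of monomials in a
configuration, counted with repetition. The minima over PCR refutations are
$\Deg(F)$ and $\MSp(F)$.
\end{defn}

Replacing $\bar x$ by $1-x$ shows that PC and PCR need the same degree. For
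clauses of bounded length, PCR simulates PC with $O(1)$ additional monomials.

A \emph{resolution refutation} is a similar sequence of sets of clauses,
ending with a set that contains the empty clause. A step erases a clause, or
adds a clause of $F$, a resolvent, or a weakening. We write $\Width(F)$,
$\CSp(F)$ and $\VSp(F)$ for the minimum over refutations of, respectively,
the largest length of a clause, the largest number of clauses in a
configuration, and the largest number of distinct variables in a
configuration.

If the clauses of $F$ have length at most $\kappa$, then
\begin{align}
\Deg(F)&\le\Width(F)+1, \label{e:degwidth}\\
\Width(F)&\le\CSp(F)+\kappa, \label{e:AD}\\
\Width(F)&\le O(\MSp(F)^2)+\kappa. \label{e:GKT}
\end{align}
The first inequality is the standard step-by-step simulation of resolution.
The second is from \cite{AD08}. The third is from \cite{GKT19}, and we use it
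only to see that our separation is optimal.

\subsection{Six choices are enough}

Call a table \emph{$R$-sparse} if for every $Y\subseteq[k]$ with $|Y|\le R$,
at most $|Y|/3$ pairs $(i,j)$ satisfy $T(i,j)\subseteq Y$.

\begin{lemma}\label{l:table}
For every integer $R\ge1$ there is an $R$-sparse table over $[k]$, where
$k=(2R)^6$.
\end{lemma}

\begin{proof}
Let each $T(i,j)$ consist of six independent uniform samples from $[k]$. Fix
$1\le r\le R$ and put $e=\lfloor r/3\rfloor+1$. The probability that some set
of size $r$ contains $T(i,j)$ for $e$ pairs is at most
\[
k^r\,k^{2e}\,(r/k)^{6e}\;\le\;k^r\,(r^6/k^4)^{r/3}
\;=\;(r^6/k)^{r/3}\;\le\;4^{-r}.
\]
The sum over $r$ is less than $1$.
\end{proof}

\subsection{Pebbling}

A white pebble \cite{CS76} marks an assumption that must be justified later.
We need a game in which every black pebble depends on at most one such
assumption.

\begin{defn}[Tied pebbling]\label{d:tied}
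A \emph{position} is a set of \emph{black pebbles} $\peb v$ and \emph{tied
pairs} $\peb{u\to v}$. A tied pair stands for a black pebble on $v$ that
depends on a white pebble on $u$. The moves are:
\begin{enumerate}
\item[(i)] add $\peb v$ if all predecessors of $v$ have black pebbles;
\item[(ii)] add $\peb{u\to v}$ if $u,u'$ are the predecessors of $v$, in
either order, and $\peb{u'}$ is present;
\item[(iii)] add $\peb{u\to w}$ if $\peb{u\to v}$ and $\peb{v\to w}$ are
present;
\item[(iv)] add $\peb v$ if $\peb u$ and $\peb{u\to v}$ are present;
\item[(v)] remove a black pebble or a tied pair.
\end{enumerate}
A \emph{tied pebbling} leads from the empty position to one containing
$\peb z$. Its \emph{cost} is the largest number of pebbles in a position,
where a tied pair counts as two. A \emph{black pebbling} is one that uses
only moves (i) and (v).
\end{defn}

\section{Connecting Refutations and Pebbling}\label{s:connect}

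The next theorem shows that a pebble costs one monomial, however large the
alphabet is.

\begin{theorem}\label{t:simulation}
Suppose that $G$ has a tied pebbling of cost $S$ with $L$ moves. Then for
every table $T$ over $[k]$ and every field, $\EF(G,T)$ has a PC refutation
with monomial space $S+O(1)$ and $O(Lk^3)$ steps. The constants are absolute.
\end{theorem}

\begin{proof}
Put $m_v^{(i)}=\prod_{l\le i}x_{v,l}$ and $m_v=m_v^{(k)}$, so that
$m_v^{(0)}=1$. We represent $\peb v$ by $m_v$ and $\peb{u\to v}$ by
$(1-m_u)m_v$. The number of monomials then equals the number of pebbles.

Call a derivation \emph{cheap} if it needs only $O(1)$ monomials beyond those
already in memory. If $f$ is in memory and has $O(1)$ monomials, we can
multiply it cheaply by any monomial: multiply by one variable at a time, and
erase each intermediate product after use. Consequently $g_1f_1+g_2f_2$ can
be derived cheaply from $f_1,f_2$ whenever all four polynomials have $O(1)$
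monomials.

For a node $v$ with predecessors $(u,u')$, we first derive
\[
r_v=(1-m_u)(1-m_{u'})\,m_v .
\]
Multiplying the step rule for $(i,j)$ by
$m_u^{(i-1)}m_{u'}^{(j-1)}\prod_{l\notin T(i,j)}x_{v,l}$ gives
\[
\bigl(m_u^{(i-1)}-m_u^{(i)}\bigr)\bigl(m_{u'}^{(j-1)}-m_{u'}^{(j)}\bigr)\,m_v .
\]
Add these up, with an inner sum over $j$ and an outer sum over $i$. Both sums
telescope, so each partial sum has at most four monomials, and the total is
$r_v$. This derivation is cheap and takes $O(k^3)$ steps.

Moves (ii), (iii) and (iv) are simulated cheaply by the identities
\begin{align*}
(1-m_u)m_v&=r_v+(1-m_u)m_v\cdot m_{u'},\\
(1-m_u)m_w&=m_w\cdot(1-m_u)m_v+(1-m_u)\cdot(1-m_v)m_w,\\
m_v&=(1-m_u)m_v+m_v\cdot m_u .
\end{align*}
For move (i) at a source we multiply $x_{v,1}$ by the other variables of $v$.
At any other node we perform (ii) and then (iv). After each move we erase
everything that does not represent a part of the new position.

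At the end $m_z$ is in memory. The target clauses cheaply give the
telescoping sum $\sum_l m_z^{(l-1)}(1-x_{z,l})=1-m_z$, and adding $m_z$ gives
$1$.
\end{proof}

\section{Pebbling Bounds}\label{s:pebbling}

\subsection{Previous results}

In the unrestricted black-white game, white pebbles save at most a quadratic
amount \cite{Me81}, and this is attained \cite{KS91}. Neither result is
needed for our proofs. In Subsection \ref{s:xor} we use two other facts about
the black-white pebbling number $BW(G)$.

\begin{theorem}[\cite{Be09,BN11,GT78}]\label{t:known}
For every graph $G$ we have $\VSp(\Peb(G))\ge BW(G)-O(1)$. There are graphs
with $O(n)$ nodes and $BW(G)=\Omega(n/\log n)$.
\end{theorem}

\subsection{Results for tied pebbling}

Fix $p\ge2$ and put $q=p^2+1$. We define \emph{modules} $M_0,M_1,\ldots$,
each with $p$ inputs and $p$ outputs. All nodes of a module other than its
inputs are called \emph{internal}.

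The module $M_0$ has inputs $a_1,\ldots,a_p$ and outputs $b_1,\ldots,b_p$.
The predecessors of $b_i$ are $a_i$ and $a_{i+1}$, with indices taken modulo
$p$.

A \emph{block} over $M_h$ is built from a copy of $M_h$, its \emph{core},
with inputs $a_i$ and outputs $b_i$. Put $c_0=b_1$, and for $i\in[p]$ add
\begin{itemize}
\item a node $c_i$ with predecessors $c_{i-1}$ and $a_i$, and
\item a node $d_i$ with predecessors $b_i$ and $c_p$.
\end{itemize}
The inputs of the block are the $a_i$ and its outputs are the $d_i$. The path
$c_0,\ldots,c_p$ cannot start until the core has been crossed, and then it
needs all the inputs again.

The module $M_{h+1}$ consists of $q$ blocks over $M_h$ in series. Output $i$
of each block is identified with input $i$ of the next. We regard a node as
belonging to the block in which it is internal.

Every module contains $p$ disjoint directed paths, its \emph{lanes}, with
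lane $i$ running from input $i$ to output $i$. In $M_0$ this is the edge
$a_ib_i$. In a block it is the lane of the core followed by the edge
$b_id_i$, and in $M_{h+1}$ these paths are concatenated.

Let $G_{p,h}$ be $M_h$, with its inputs as sources and its first output as
target. The number $n_h$ of internal nodes satisfies $n_0=p$ and
$n_{h+1}=q(n_h+2p)$. Hence $n_h+3p\le4pq^h$.

\begin{theorem}\label{t:gap}
The graph $G_{p,h}$ has a tied pebbling of cost at most $p+2h+4$ with
$O(n_h)$ moves. Every black pebbling of it has cost at least $ph+1$.
\end{theorem}

We begin with the upper bound.

\begin{proof}[Proof of the upper bound]
We show by induction that black pebbles on the inputs of $M_h$ can be
exchanged for black pebbles on its outputs at cost at most $p+2h+4$.

For $M_0$, pebble $b_1,\ldots,b_p$ in order. Remove $a_i$ after pebbling
$b_i$, except that $a_1$ is removed last. This costs $p+2$.

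For $M_{h+1}$ we cross the blocks one after another. Suppose that the inputs
$a_i$ of a block are pebbled.
\begin{enumerate}
\item Obtain $\peb{c_0\to c_1}$ by move (ii). For $i=2,\ldots,p$, obtain
$\peb{c_{i-1}\to c_i}$ by (ii) and $\peb{c_0\to c_i}$ by (iii), and remove
the two pairs just used. This costs at most $p+6$.
\item Keep $\peb{c_0\to c_p}$ and cross the core. By induction this costs at
most $(p+2h+4)+2$.
\item Now $c_0=b_1$ has a black pebble. Obtain $\peb{c_p}$ by (iv) and remove
the tied pair. For each $i$, pebble $d_i$ and remove $b_i$. Finally remove
$c_p$. This costs at most $p+3$.
\end{enumerate}
The number of moves is $O(1)$ per node.
\end{proof}

The lower bound is the special case of the next lemma in which $M$ is the
whole graph. We use a simple observation about black pebbling. Suppose that a
directed path has no pebble at time $t$ and that its last node has one at a
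later time $t'$. Then all its nodes receive pebbles during $(t,t']$, and they
do so for the first time in the order of the path.

\begin{lemma}\label{l:black}
Let $M$ be a copy of $M_h$ inside a graph that is being black pebbled.
Suppose that no internal node of $M$ is pebbled at time $t_0$, and that an
output of $M$ is pebbled at time $t_1>t_0$. Then at some time in $(t_0,t_1]$
at least $ph+1$ internal nodes of $M$ are pebbled.
\end{lemma}

\begin{proof}
The case $h=0$ is immediate. Assume the lemma for $h$, and let $M$ be a copy
of $M_{h+1}$. Suppose for a contradiction that its blocks together never hold
more than $ph+p$ pebbles during $[t_0,t_1]$.

A \emph{run} of a block is an interval $[t,t']\subseteq[t_0,t_1]$ such that
the block is empty at time $t$, is nonempty throughout $(t,t']$, and has a
pebbled output at time $t'$. If a block is empty at the start of a
subinterval of $[t_0,t_1]$ and has a pebbled output at its end, then this
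subinterval contains a run. In particular block $q$ has a run.

In a run $[t,t']$, the nodes $c_1,\ldots,c_p$ of the block all receive
pebbles, and $c_1$ is the first of them to do so. Just before that, the
output $c_0$ of the core is pebbled. By induction there is a time $\tau>t$,
earlier than the first pebbling of any of $c_1,\ldots,c_p$, at which the core
holds at least $ph+1$ pebbles. Call $\tau$ the \emph{critical time} of the
run. By our assumption,
\begin{equation}\label{e:few}
\text{at a critical time, the other blocks together hold at most $p-1$ pebbles.}
\end{equation}

\medskip\noindent
{\bf Claim:} If $[t,t']$ is a run of block $j>p$ with critical time $\tau$,
then $[\tau,t']$ contains a run of some block $j'$ with $j-p\le j'<j$.

\medskip
By (\ref{e:few}), at time $\tau$ one of the $p$ blocks preceding block $j$ is
empty. Call it $j'$. Also by (\ref{e:few}), some lane $i$ has no pebble in
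blocks $1,\ldots,j-1$ at that time. The node $c_i$ of block $j$ receives a
pebble during $(\tau,t']$, and this requires a pebble on input $i$ of block
$j$. Apply the observation to the part of lane $i$ from output $i$ of block
$j'$ to this input. It shows that output $i$ of block $j'$ is pebbled at some
time in $(\tau,t']$. This proves the Claim.

Start from a run of block $j_0=q$ and apply the Claim $p$ times. This is
possible because $q-(p-1)p>p$. We obtain nested runs of blocks
$j_0>j_1>\cdots>j_p$. Each of these blocks is nonempty throughout all the
later runs. At the critical time of the last run, the blocks
$j_0,\ldots,j_{p-1}$ therefore hold at least $p$ pebbles, contradicting
(\ref{e:few}).
\end{proof}

\section{Space and Degree Bounds}\label{s:bounds}

We combine the preceding bounds with the degree lower bound of Subsection
\ref{s:degree}.

\begin{theorem}[Separation]\label{t:main}
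For all $p\ge2$ and $h\ge1$ there is an unsatisfiable 8-CNF formula $F_{p,h}$
of size $p^{O(h)}$ with the following properties over every field.
\begin{enumerate}
\item[(a)] It has a PC refutation with monomial space $p+2h+O(1)$, whose
length is polynomial in the size of the formula.
\item[(b)] $\Deg(F_{p,h})>ph/3$, \ $\Width(F_{p,h})>ph/3-1$, \ and \
$\CSp(F_{p,h})>ph/3-9$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T$ be a $(ph+2)$-sparse table over $[k]$, with $k=(2ph+4)^6$ (Lemma
\ref{l:table}), and put $F_{p,h}=\EF(G_{p,h},T)$. This formula has
$\Theta(n_hk^2)=p^{O(h)}$ clauses. Part (a) follows from Theorems
\ref{t:simulation} and \ref{t:gap}. The degree bound follows from Theorem
\ref{t:gap} and Theorem \ref{t:degree} below, with $W=ph$. The other two
bounds then follow from (\ref{e:degwidth}) and (\ref{e:AD}).
\end{proof}

\begin{cor}[Tight quadratic gap]\label{c:tight}
The formulas $F_{s,s}$ have size $2^{O(s\log s)}$ and satisfy, over every
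field,
\[
\MSp=\Theta(s),\qquad \Deg=\Theta(s^2),\qquad \Width=\Theta(s^2),\qquad
\CSp=\Omega(s^2).
\]
Among formulas with clauses of bounded length, no asymptotically larger gap
between monomial space and degree or width is possible.
\end{cor}

\begin{proof}
Combine Theorem \ref{t:main} with (\ref{e:degwidth}) and (\ref{e:GKT}).
\end{proof}

The same asymptotic bounds hold for 3-CNF formulas. Split each clause into a
chain of 3-clauses using fresh variables. The original clause can be
recovered with $O(1)$ monomials. The degree drops by at most a constant
factor, because each fresh variable can be replaced by a polynomial of degree
at most $8$ in the variables of its clause.

\subsection{Degree lower bounds}\label{s:degree}

\begin{theorem}\label{t:degree}
Suppose that $G$ has no black pebbling of cost at most $W$, and let $T$ be
$(W+2)$-sparse. Then $\Deg(\EF(G,T))>W/3$ over every field.
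\end{theorem}

The proof constructs a linear map that sends every line of a low-degree PC
derivation to $0$, and sends $1$ to $1$. The map reduces each monomial modulo
the constraints on a small set of variables around it. We first define these
sets and constraints.

Call a set of variables \emph{closed} if, whenever it contains the head of a
rule, it also contains the body. Such a rule \emph{belongs} to the set. An
intersection of closed sets is closed, so every set $A$ has a smallest closed
superset $\cl(A)$. The empty set is closed.

\begin{lemma}\label{l:closure}
If $|A|\le W/3$ then $|\cl(A)|\le3|A|$.
\end{lemma}

\begin{proof}
Build $\cl(A)$ by repeatedly adding the body of a rule whose head is present
and whose body is not yet wholly present. After $e$ additions the current set
$A'$ contains the heads of $e$ distinct step rules, and $|A'|\le|A|+2e$. If
$|A'|\le W+2$, then sparsity, applied at each node separately, gives
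$e\le|A'|/3$. It follows that $|A'|\le3|A|\le W$. The next addition leaves
the size at most $W+2$, so the bound persists to the end.
\end{proof}

Call a set of nodes \emph{reachable} if it is a position that can be reached
from the empty one by moves (i) and (v), never using more than $W$ pebbles.
Subsets of reachable sets are reachable, and no reachable set contains $z$.

For a closed set $A$ with $|A|\le W$, let $\Sol(A)$ consist of the truth
assignments to $A$ such that
\begin{itemize}
\item every rule belonging to $A$ is satisfied, and
\item the set of nodes that have a true variable is reachable.
\end{itemize}
These assignments also satisfy every target clause whose variable is in $A$.
The set $\Sol(\emptyset)$ consists of the empty assignment.

Order the variables so that those of earlier nodes are smaller. The next
lemma is where the black pebbling rule enters. A solution can be extended by
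giving new values only to nodes whose predecessors already have values.

\begin{lemma}\label{l:extend}
Let $A\subseteq B$ be closed, with $|B|\le W$. Restriction maps $\Sol(B)$
into $\Sol(A)$. Moreover, there is a map $\sigma:\Sol(A)\to\Sol(B)$ such that
$\sigma(a)$ extends $a$, and the value of $\sigma(a)$ at each
$x\in B\setminus A$ depends only on the values of $a$ at variables smaller
than $x$.
\end{lemma}

\begin{proof}
The first statement is clear. To define $\sigma(a)$, go through the variables
$x\in B\setminus A$ in increasing order. Make $x$ true if and only if it lies
in the head of a rule that belongs to $B$ and whose body variables are all
true. Body variables are at earlier nodes, so this is well defined and has
the stated dependence.

Consider a rule belonging to $B$. If its head lies in $A$, then it belongs to
$A$ and $a$ satisfies it. Otherwise its head contains a variable of
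$B\setminus A$, which is made true whenever the body is true. So the rule is
satisfied in both cases.

It remains to check reachability. Start from the reachable set of nodes that
have a true variable under $a$. In topological order, add the other nodes
that have a true variable under $\sigma(a)$. Each is a source or has both
predecessors already present, so each addition is a move (i). At most
$|B|\le W$ pebbles are used.
\end{proof}

Order the multilinear monomials lexicographically: $t'<t$ if the largest
variable occurring in exactly one of them occurs in $t$. A multilinear
monomial over $A$ is \emph{standard for $A$} if, as a function on $\Sol(A)$,
it is not a linear combination of smaller multilinear monomials over $A$. The
standard monomials form a basis of the functions on $\Sol(A)$. For a
polynomial $f$ over $A$, let $\NF_A(f)$ be the unique combination of standard
monomials that agrees with $f$ on $\Sol(A)$.

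\begin{lemma}\label{l:normal}
If $A\subseteq B$ are closed, $|B|\le W$, and $f$ is a polynomial over $A$,
then $\NF_B(f)=\NF_A(f)$.
\end{lemma}

\begin{proof}
By restriction, $\NF_A(f)$ agrees with $f$ on $\Sol(B)$. So it suffices to
show that a monomial $t$ which is standard for $A$ is standard for $B$.

Suppose instead that $t=\sum_{t'<t}\gamma_{t'}t'$ on $\Sol(B)$. Composing
with $\sigma$ gives $t=\sum_{t'<t}\gamma_{t'}\,(t'\circ\sigma)$ on $\Sol(A)$.
Fix $t'$, and let $x$ be the largest variable on which $t$ and $t'$ differ.
Then $x$ occurs in $t$ and not in $t'$.

The variables of $t'$ above $x$ are exactly those of $t$ above $x$. They lie
in $A$, so $\sigma$ leaves them unchanged. By Lemma \ref{l:extend}, every
other variable of $t'$ becomes a function of the variables of $A$ below $x$.
Hence $t'\circ\sigma$ is the part of $t$ above $x$, multiplied by a
multilinear polynomial in the variables of $A$ below $x$. Every monomial of
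this product is smaller than $t$. So $t$ is not standard for $A$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
For a monomial $t$, write $\cl(t)$ for the closure of its set of variables.
Whenever $|\cl(t)|\le W$, define
\[
\rho(t)=\NF_{\cl(t)}(t),
\]
and extend $\rho$ linearly. By Lemma \ref{l:closure}, $\rho$ is defined on
all polynomials of degree at most $W/3$. By Lemma \ref{l:normal},
\begin{equation}\label{e:rho}
\rho(f)=\NF_B(f)\quad\text{for every closed $B$ with $|B|\le W$ and every $f$ over $B$.}
\end{equation}

We show that $\rho(f)=0$ for every polynomial $f$ in a PC derivation of
degree at most $W/3$. This suffices, since $\rho(1)=\NF_\emptyset(1)=1$.

Suppose that $f$ is the polynomial of a clause, or is $x^2-x$. Its number of
variables is at most its degree, so their closure $B$ has size at most $W$.
The polynomial $f$ vanishes on $\Sol(B)$, and (\ref{e:rho}) gives
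$\rho(f)=0$. Linear combinations are handled by linearity.

Finally, suppose that $xf$ is derived from $f$, where $\rho(f)=0$. Let $t$ be
a monomial of $f$ and put $B=\cl(xt)$. Then $|B|\le W$, because $xt$ has
degree at most $W/3$. The polynomial $\rho(t)$ is over $\cl(t)\subseteq B$
and agrees with $t$ on $\Sol(B)$. By (\ref{e:rho}),
\[
\rho(xt)=\NF_B(xt)=\NF_B(x\,\rho(t))=\rho(x\,\rho(t)).
\]
Summing over the monomials of $f$, with their coefficients, gives
$\rho(xf)=\rho(x\,\rho(f))=0$.
\end{proof}

\subsection{Monomial space lower bounds}\label{s:xor}

The saving in Theorem \ref{t:main} comes from long monomials. We now show
that XOR substitution makes them useless: a configuration with $s$ monomials
then carries information about at most $3s$ of the original variables.

Let $F$ have variables $x_1,\ldots,x_n$. The formula $F[\oplus]$ is obtained
by replacing each $x_i$ by $x_i'\oplus x_i''$ and expanding each clause into
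an equivalent set of clauses.

\begin{theorem}\label{t:xor}
Let the clauses of $F$ have length at most $\kappa$. If $F[\oplus]$ has a PCR
refutation with monomial space $s$ over some field, then
$\VSp(F)\le3s+\kappa$.
\end{theorem}

For truth assignments $\alpha$ and $r$ to $n$ variables, let $\alpha\circ r$
be the assignment with $x_i'=r_i$ and $x_i''=r_i\oplus\alpha_i$, and with
twins complemented. It \emph{satisfies} a configuration if all the
polynomials in it vanish.

A \emph{pairing} is a set of 2-clauses on pairwise disjoint pairs of the
variables $r_i$. Every pairing is satisfiable. For a configuration
$\mathcal M$, let $Z(\mathcal M)$ be the set of $\alpha$ for which there is a
pairing $\Phi$ such that $\alpha\circ r$ satisfies $\mathcal M$ whenever $r$
satisfies $\Phi$.

\begin{lemma}\label{l:local}
For every set $\mathcal S$ of at most $s$ monomials there is a set
$U\subseteq[n]$ with $|U|\le3s$ and the following property. If all monomials
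of $\mathcal M$ lie in $\mathcal S$, then membership of $\alpha$ in
$Z(\mathcal M)$ depends only on $\alpha|_U$.
\end{lemma}

\begin{proof}
For $\Gamma\subseteq\mathcal S$, let $I(\Gamma)$ be the set of indices $i$
such that $x_i'$, $x_i''$ or one of their twins occurs in $\Gamma$. Choose
$\Gamma$ to maximize $3|\Gamma|-|I(\Gamma)|$, and put $U=I(\Gamma)$.
Comparison with the empty set gives $|U|\le3s$.

Call the monomials of $\mathcal S\setminus\Gamma$ \emph{outer}. By
maximality, every set $\Delta$ of outer monomials satisfies
$|I(\Delta)\setminus U|\ge3|\Delta|$. By Hall's theorem there are pairwise
disjoint triples $J_m\subseteq I(\{m\})\setminus U$, one for each outer $m$.
For any $\alpha$ and any $i\in J_m$, some value of $r_i$ forces $m$ to vanish
at $\alpha\circ r$. We say that this value \emph{kills} $m$ over $\alpha$.

Suppose that $\Phi$ witnesses $\alpha\in Z(\mathcal M)$, and that $\beta$
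agrees with $\alpha$ on $U$. Call an index $i\notin U$ \emph{anchored} if
$\Phi$ pairs it with an index in $U$. In that case let $\lambda_i$ be the
literal of its clause whose index is in $U$. Let $\Phi'$ consist of:
\begin{enumerate}
\item the clauses of $\Phi$ with both indices in $U$;
\item for each outer $m$ with at least two anchored indices in $J_m$, the
clause $\lambda_i\vee\lambda_j$ for two such indices $i,j$;
\item for each outer $m$, a clause on two indices of $J_m$, saying that at
least one of them has a value that kills $m$ over $\beta$.
\end{enumerate}
These clauses are on disjoint pairs, so $\Phi'$ is a pairing. We show that it
witnesses $\beta\in Z(\mathcal M)$.

Let $r'$ satisfy $\Phi'$. By item 3, all outer monomials vanish at
$\beta\circ r'$. We construct an $r$ that agrees with $r'$ on $U$, satisfies
$\Phi$, and kills all outer monomials over $\alpha$.

If $m$ has a clause in item 2, choose an index $i$ from that item for which
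$\lambda_i$ is true, and set $r_i$ to kill $m$. Every other outer $m$ has at
least two unanchored indices in $J_m$. Partition the unanchored indices
outside $U$ into the pairs of $\Phi$ and singletons. Any $e$ of these
monomials have at least $2e$ unanchored indices in their triples, and these
meet at least $e$ classes. By Hall's theorem we can choose one such index for
each monomial, all from different classes. Set it to kill the monomial.

The clauses of $\Phi$ inside $U$ hold by item 1. Every other clause of $\Phi$
either holds through a true literal $\lambda_i$, or still has an unset index
outside $U$. Use these indices to satisfy the remaining clauses, and complete
$r$ arbitrarily.

Now $\alpha\circ r$ satisfies $\mathcal M$. The monomials of $\Gamma$ have
the same values at $\alpha\circ r$ and $\beta\circ r'$, and the outer
monomials vanish at both. So $\beta\circ r'$ satisfies $\mathcal M$.
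\end{proof}

\begin{proof}[Proof of Theorem \ref{t:xor}]
Let $\mathcal M_0,\ldots,\mathcal M_L$ be the refutation, and put
$Z_t=Z(\mathcal M_t)$. Then $Z_0$ contains all assignments and $Z_L$ is
empty. Suppose that step $t+1$ adds an axiom coming from a clause $C$ of $F$.
If $\alpha\in Z_t$ satisfies $C$, then every $\alpha\circ r$ satisfies that
axiom, so $\alpha\in Z_{t+1}$. For every other step, soundness gives
$Z_t\subseteq Z_{t+1}$.

Let $D_t$ be a CNF formula that defines $Z_t$ and uses only the variables on
which $Z_t$ depends. We take $D_0$ to be empty and $D_L$ to consist of the
empty clause. One of $\mathcal M_t,\mathcal M_{t+1}$ contains the other.
Applying Lemma \ref{l:local} to the monomials of the larger one shows that
$D_t$ and $D_{t+1}$ together mention at most $3s$ variables.

The formula $D_{t+1}$ is implied by $D_t$ and at most one clause of $F$.
Resolution with weakening is implicationally complete, so it derives
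$D_{t+1}$ from these using at most $3s+\kappa$ variables. After each such
derivation, erase everything except $D_{t+1}$. This gives the required
refutation.
\end{proof}

\begin{cor}\label{c:xor}
Over every field, $\MSp(\Peb(G)[\oplus])\ge BW(G)/3-O(1)$. Hence there are
6-CNF formulas of size $O(n)$ that have resolution refutations of length
$O(n)$ and width $O(1)$, but require monomial space $\Omega(n/\log n)$.
\end{cor}

\begin{proof}
The lower bounds follow from Theorems \ref{t:xor} and \ref{t:known}. For the
upper bound, derive the two clauses of $x_v'\oplus x_v''$ for each node $v$
in topological order. Each node takes $O(1)$ steps on at most six variables.
\end{proof}

\section{Conclusion}\label{s:conclusion}

The largest possible ratio of degree or width to monomial space $s$ is
$\Theta(s)$, for formulas with clauses of bounded length. In particular,
linear lower bounds on monomial space cannot be deduced from a general
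inequality in terms of width or degree. They must use some further property
of the formula, as Theorem \ref{t:xor} uses the XOR structure.

Two questions are left open. The first concerns the size of the formulas. For
fixed $h$, Theorem \ref{t:main} gives formulas of size polynomial in $p$
whose degree exceeds their monomial space by a factor close to $h/3$ or more.
For the quadratic gap the size is $2^{O(s\log s)}$. Can the gap be quadratic
for formulas of size polynomial in $s$?

The second concerns clause space. Our lower bound on it passes through width,
so by (\ref{e:GKT}) this method cannot give more than a quadratic separation
from monomial space. We do not know whether clause space is bounded by any
polynomial in monomial space.

\end{document}
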